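# Merging Players in Unate Games: A Dichotomy for Unate Promise CSPs

Claude

*Autonomous unpublished manuscript*

## Abstract

In a promise constraint satisfaction problem, each constraint has a strong and a weak form, and one must tell strongly satisfiable instances from those that are not even weakly satisfiable. Over the Boolean domain, the complexity of such a problem is determined by a family of voting games, its polymorphisms, which is closed under merging players. The problem is *unate* if in each of these games every player can push the outcome in one direction only.

We classify all unate problems. If the polymorphisms include arbitrarily large symmetric games or (possibly negated) alternating threshold games, the problem is solvable in polynomial time. In every other case it is NP-hard. The reduction starts from the recent $d$-to-1 theorem with perfect completeness and does not assume the Rich 2-to-1 Conjecture.

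The proof follows the power of a player as identities are split and merged. In games that are far from monotone, a bounded set of players retains power after annexing weak players. In the remaining games, a fixed-point argument finds a bloc that is powerful both before and after a merge.

## 1. Introduction

Every constraint satisfaction problem (CSP) over a finite domain is either in P or NP-complete (Schaefer, 1978; Bulatov, 2017; Zhuk, 2020). For *promise* CSPs (Austrin, Guruswami, & Håstad, 2017), no such dichotomy is known even over the Boolean domain. The complexity of a promise CSP depends only on its *polymorphisms*, so it is natural to classify the problems whose polymorphisms lie in a given class of Boolean functions.

A Boolean function is a voting game, and identifying variables amounts to merging players. A typical hardness proof selects a few powerful players in each game and shows that the selection survives merging. It therefore needs bounds on how power changes when players merge or split.

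Aziz, Bachrach, Elkind, and Paterson (2011) obtained such bounds in their study of false-name manipulation. Their key observation is that when a player is pivotal, one of his false identities is pivotal for a closely related coalition. They also bound the power that a player can lose by annexing another. We use these two ideas to classify *unate* promise CSPs, in which each player of each polymorphism either never hurts or never helps a coalition. Unate games include all monotone games and all weighted games with weights of either sign. The difficulty is that players of opposite signs may cancel when they merge, and there are no weights with which to track the cancellation.

We prove the following.

- A unate promise CSP is NP-hard unless it has symmetric, alternating threshold, or negated alternating threshold polymorphisms of arbitrarily large arity. In those cases it is in P by a known algorithm (Theorem 18).

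- On the hard side, every polymorphism either is nearly monotone up to negation, or has a bounded set of players one of whom is powerful after any bounded merge that keeps them apart (Theorem 15).

- If a nearly monotone polymorphism on the hard side can be merged in sufficiently many independent directions, then in one of them a powerful bloc before the merge lies inside a powerful bloc after it (Corollary 17).

### 1.1 Related Work

The algebraic theory of promise CSPs was developed by Brakensiek and Guruswami (2021) and by Barto, Bulín, Krokhin, and Opršal (2021). Ficak, Kozik, Olšák, and Stankiewicz (2019) completed the classification of Boolean problems with symmetric relations.

Two subclasses of the unate problems have been classified. Brakensiek, Guruswami, and Sandeep (2023) treated monotone polymorphisms, assuming the Rich 2-to-1 Conjecture of Braverman, Khot, and Minzer (2021). They brought the Shapley–Shubik index into this area, and showed that random pairwise merges preserve large index values while adversarial ones need not. Banakh and Kozik (2024) treated linear threshold polymorphisms unconditionally. From them we take the idea of considering only merges that are injective on the selected players, which builds on the smooth Label Cover of Khot (2002).

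Our reduction uses tuples of constraints, as in the multilayered construction of Dinur, Guruswami, Khot, and Regev (2005). The fixed-point step is a variant of the Lebesgue covering theorem and the multidimensional Hex theorem (Gale, 1979). Our comparisons between coalitions are a signed form of the desirability relation of simple games (Taylor & Zwicker, 1999).

### 1.2 Recent Work

Austrin, Håstad, and Martinsson (2026) studied unate polymorphisms combinatorially. The work closest to ours is that of Banakh and Michno (2026). They show that a unate problem is tractable under a sharp-threshold condition. Assuming the Rich 2-to-1 Conjecture, they also show that it is NP-hard if every polymorphism has an influential coordinate. They leave the classification open.

Khot's $d$-to-1 Conjecture with perfect completeness was proved for $d=4$ by Fei, Minzer, and Wang (2026) and for $d=2$ by OpenAI (2026). Both are preprints, and either suffices for us. The statement we use gives no control over which players are merged, so the arguments based on random merges do not apply to it.

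## 2. Preliminaries and Notation

We write $[n]=\{1,\dots,n\}$.

### 2.1 Games and Merging

A *game* on a finite set $X$ of players is a function $f:2^X\to\{0,1\}$. It is *monotone* if $S\subseteq T$ implies $f(S)\le f(T)$, and *symmetric* if $f(S)$ depends only on $|S|$. The *alternating threshold* game $\mathrm{AT}_{2L+1}$ has two groups of players, of sizes $L+1$ and $L$. A coalition wins it if it has more members in the first group than in the second.

A map $\pi:X\to Y$ defines the *minor* $f^\pi(S)=f(\pi^{-1}(S))$, in which each fiber of $\pi$ has merged into one player. We identify the players of $f^\pi$ with these fibers. The map is *$d$-to-1* if every fiber has at most $d$ elements.

A coalition $Z$ is *positive* if $f(S\cup Z)\ge f(S\setminus Z)$ for all $S$, and *negative* if the reverse inequality holds for all $S$. It may be both. The following fact is immediate.

**(F1)** A disjoint union of positive coalitions is positive, and a disjoint union of negative coalitions is negative.

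A game is *unate* if it has a *signature*, that is, a partition of $X$ into a set $P$ of positive players and a set $N$ of negative players. It is *totally unate* if every coalition is positive or negative. If all minors of $f$ are unate, then $f$ is totally unate, since any coalition can be merged into one player.

### 2.2 Promise Constraint Satisfaction

A Boolean *template* $\Gamma$ is a finite list of pairs $(R_i,R_i')$ of relations on $\{0,1\}$, the two relations in a pair having equal arity. We require that some map $\{0,1\}\to\{0,1\}$ sends every $R_i$ into $R_i'$.

**Name**: $\mathrm{PCSP}(\Gamma)$
**Instance**: A set of variables and a list of constraints, each consisting of an index $i$ and a tuple of variables.
**Question**: Answer "yes" if some assignment puts each tuple in its relation $R_i$, and "no" if no assignment puts each tuple in its relation $R'_i$.

A function $f:\{0,1\}^X\to\{0,1\}$ is a *polymorphism* of $\Gamma$ if, for every $i$, applying $f$ to the rows of a matrix with columns in $R_i$ gives a tuple in $R_i'$. We view polymorphisms as games. They form a class $\mathrm{Pol}(\Gamma)$ that is closed under minors. The template is *unate* if all its polymorphisms are unate.

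### 2.3 Power Indices

We measure power in games whose players split at random. A *scheme* on $X$ is a partition of $X$ into *units*, together with independent random partitions of the units into *identities*. The *width* of a unit is the largest number of identities it has with positive probability. Each unit has one of $\kappa$ *types*, where $\kappa\in\{1,2\}$.

Given $p\in[0,1]^\kappa$, we form a random coalition $x$ as follows. We sample the identities, and each identity then joins $x$ independently, with the probability that $p$ assigns to its type. Fix $\gamma\in(0,1/4)$, and put $\Omega=[\gamma,1-\gamma]^\kappa$ and $\Omega'=[2\gamma,1-2\gamma]^\kappa$. For a game $f$ and a set $U\subseteq X$, define

$$\mu_f(p)=\mathbb E f(x),\qquad I_U(p)=\mathbb E[f(x\cup U)-f(x\setminus U)],\qquad g_U(f)=\int_\Omega I_U(p)\,dp .$$

We write $\mathrm{Var}_p f=\mu_f(p)(1-\mu_f(p))$.

**(F2)** Let $p\in\Omega$, and take some units of total width at most $w$. Suppose that each of them is put entirely inside $x$, put entirely outside $x$, or left alone, by a rule independent of $x$. Then the expectation of any nonnegative function of $x$ grows by a factor of at most $\gamma^{-w}$.

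Indeed, a deterministic rule has the same effect as conditioning on an event of probability at least $\gamma^w$.

For a unate game, the *standard scheme* has singleton units and the two types $P$ and $N$. We then write $p=(s,t)$, so $\mu_f$ is nondecreasing in $s$ and nonincreasing in $t$. In this scheme $|I_{\{i\}}|$ is the probability that $i$ is pivotal, and we define the *power* of $i$ as

$$\varphi_i(f)=|g_{\{i\}}(f)|.$$

Power does not depend on the choice of signature, and is unchanged by negating inputs or the output. By Owen's (1972) formula, it is a truncated two-parameter version of the Shapley–Shubik index.

### 2.4 Results from the Literature

A *$d$-to-1 instance* is a bipartite multigraph with a probability distribution on its edges, alphabets $\Sigma$ and $\Sigma'$ for the left and right vertices, and a $d$-to-1 map $\pi_e:\Sigma\to\Sigma'$ for each edge $e$. A labeling satisfies $e$ if $\pi_e$ sends the left label to the right label. The *value* is the largest probability, over labelings, that a random edge is satisfied.

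**Theorem 1** (Fei et al., 2026, Theorem 1.6; OpenAI, 2026, Theorem 1.1). *There is an integer $d$ such that for every $\delta>0$, over alphabets of size depending only on $\delta$, it is NP-hard to distinguish satisfiable $d$-to-1 instances from those of value at most $\delta$.*

We fix this $d$ throughout.

**Theorem 2** (Brakensiek, Guruswami, Wrochna, & Živný, 2020). *Suppose that for every $L$ some polymorphism of $\Gamma$ has a partition of its players into groups of size at least $L$, and is invariant under permutations within the groups. Then the polynomial-time BLP+Affine algorithm solves $\mathrm{PCSP}(\Gamma)$.*

**Theorem 3** (Talagrand, 1994; see Hatami, 2009). *There is a constant $C_0$ with the following property. Let $h$ be a $\{0,1\}$-valued function on a finite product probability space, and let $I_i$ be the probability that $h$ is nonconstant on a random line in direction $i$. Then $\mathrm{Var}\,h\le C_0\sum_i I_i/\ln(e/I_i)$.*

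This form follows from Talagrand's inequality for the uniform cube by the reduction of Bourgain, Kahn, Kalai, Katznelson, and Linial (1992). Approximate each factor by a uniform space $\{0,\dots,2^r-1\}$, and sort the values of $h$ along the lines in each direction in turn. This preserves the variance and increases no $I_i$. The binary digits of coordinate $i$ then have influences at most $I_i$ each, and at most $2I_i$ in total.

**Theorem 4** (Talagrand, 1995, Theorem 3.1.1). *Let $A,A'$ be events of positive probability in a finite product space. With probability at least $1-2^{-u}/(\Pr[A]\Pr[A'])$, a random point $x$ admits $y\in A$ and $y'\in A'$ such that $x_i\notin\{y_i,y_i'\}$ for fewer than $u$ indices $i$.*

## 3. Unate Games: Examples

Just as the constraint $x\le y$ forces monotonicity, a single constraint forces total unateness.

**Example 5. [A unate template]** Let $R$ consist of $(0,1,0,1)$ and all tuples $(a,a,b,b)$. Let $R'$ consist of all 4-tuples except $(0,1,1,0)$ and $(1,0,0,1)$. The rows of a matrix with columns in $R$ have the form $S,\ S\cup Z,\ S',\ S'\cup Z$, with $Z$ disjoint from $S$ and $S'$. Hence the polymorphisms of $(R,R')$ are exactly the totally unate games, and every template containing this pair is unate.

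Such games need not be monotone or weighted.

**Example 6. [Tie-breaking]** Let $h$ be any monotone game, and let $f$ be the majority of $x_1$, $x_2$ and $1-h(y)$. A coalition containing $x_1$ or $x_2$ is positive, and every other coalition is negative. If $h$ is not weighted, neither is $f$.

Merging players of opposite signs can create power or destroy it.

**Example 7. [Cancellation]** Let $f=1$ if and only if $z+2\sum_{i\le n}(y_i-y_i')\ge1$. Merging each $y_i$ with $y_i'$ makes $z$ a dictator. For large $n$, the player $z$ had almost no power before the merge. For $n=1$, the powerful player $y_1$ becomes a dummy by annexing $y_1'$.

## 4. Splitting: Bounds on Power

In this section $h$ is a monotone game, $\mu=\mu_h$, and $\partial=\sum_{i\le\kappa}\partial/\partial p_i$. The first lemma carries the counting argument of Aziz et al. (2011, Theorems 6 and 7) over to schemes.

**Lemma 8.** *In any scheme, the units of width at most $D$ satisfy $\sum_U I_U(p)\le\gamma^{-D}\partial\mu(p)$ for $p\in\Omega$. Moreover, $\int_\Omega\partial\mu\le2$, so these units satisfy $\sum_U g_U(h)\le2\gamma^{-D}$.*

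*Proof.* Condition on the partition into identities. The expectation of $h$ is affine in the joining probability of each identity. Hence $\partial\mu$ is the expected number of pivotal identities (the Margulis–Russo formula).

Pass from $x\setminus U$ to $x\cup U$ by adding the identities of $U$ one at a time. By (F2), applied with the identities as units, the expected gain at each step is at most $\gamma^{-D}$ times the probability that this identity is pivotal for $x$. Summing over units and averaging over partitions gives the first claim.

Each partial derivative of $\mu$ is nonnegative and has integral at most 1. This gives the second claim. □

In particular, negating the inputs in $N$ shows that $\sum_i\varphi_i(f)\le2/\gamma$ for every unate game $f$. Lemma 8 also shows that power is stable when all units change their behavior slightly, however many units there are.

**Lemma 9.** *Consider two schemes with the same units and types, and with widths at most $D$. Suppose that for each unit the two random partitions are within total variation distance $\delta$. Then for each unit $U$, the two values of $g_U(h)$ differ by at most $4\delta\gamma^{-D}$.*

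*Proof.* Let $h'$ be either of the monotone games $S\mapsto h(S\cup U)$ and $S\mapsto h(S\setminus U)$. For $z\in[0,1]$, let each unit independently follow the second scheme with probability $z$, and the first otherwise.

The derivative of $\mathbb E h'(x)$ with respect to $z$ is a sum over units $V$ of the effect of switching $V$ between the two schemes. Since $h'(x\setminus V)\le h'(x)\le h'(x\cup V)$, this effect is at most $\delta I_V$ in absolute value, where $I_V$ refers to $h'$ and the mixed scheme. By Lemma 8, $\int_\Omega\mathbb E h'$ changes by at most $2\delta\gamma^{-D}$ between $z=0$ and $z=1$. Adding the bounds for the two games $h'$ proves the lemma. □

Kalai (2004) showed that a monotone game without powerful players has a sharp threshold. We need a version in which the bound for unsplit units does not depend on the widths of the other units.

**Theorem 10.** *For every $\alpha>0$ there are numbers $\eta_1,\eta_2,\ldots\in(0,1)$, depending only on $\alpha$ and $\gamma$, with the following property. Suppose that a scheme has widths at most $D$ and $\int_{\Omega'}\mathrm{Var}_p h\,dp\ge\alpha$. Then some unit of width 1 has $g_U(h)>\eta_1$, or some unit of larger width has $g_U(h)>\eta_D$.*

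*Proof.* Let $U$ have width at most $w$, and put $\mu^-(p)=\mathbb E h(x\setminus U)$. Then $\partial\mu^-$ is the expected number of pivotal identities outside $U$, conditioned on $x\cap U=\emptyset$. Hence $\partial\mu^-\le\gamma^{-w}\partial\mu$ on $\Omega$.

Let $p\in\Omega'$, $0<\sigma\le\gamma$ and $p'\in p+[0,\sigma]^\kappa$. Both $\mu^-$ and $\mathbb E h(x\cup U)$ are nondecreasing in each parameter, so

$$I_U(p)\le I_U(p')+\mu^-(p+\sigma\mathbf 1)-\mu^-(p).$$

Averaging over $p'$ gives

$$I_U(p)\le\sigma^{-2}g_U(h)+\gamma^{-w}\big(\mu(p+\sigma\mathbf 1)-\mu(p)\big).$$

Therefore any family of units of width at most $w$ with $g_U(h)\le\eta$ satisfies

$$\int_{\Omega'}\max_U I_U(p)\,dp\le\sigma^{-2}\eta+2\sigma\gamma^{-w}.\tag{1}$$

Choose $\xi_w\in(0,1)$ with $2C_0\gamma^{-w}/\ln(e/\xi_w)\le\alpha/5$. Then choose $\sigma$, and after it $\eta=\eta_w$, so that the right side of (1) is at most $\alpha\xi_w/5$.

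Suppose that the conclusion fails. Apply (1) to the units of width 1 with $w=1$, and to the other units with $w=D$. For each family, the set where $\max_U I_U>\xi_w$ has measure at most $\alpha/5$. Outside these two sets, apply Theorem 3 with one coordinate for each unit. By Lemma 8, each family contributes at most $\alpha/5$ to the integral of the resulting bound. Thus $\int_{\Omega'}\mathrm{Var}_ph\,dp\le4\alpha/5$, a contradiction. □

## 5. Existence of a Powerful Player

In Sections 5 and 6 we fix an integer $L\ge2$ and a class $\mathcal M$ of unate games that is closed under minors and under $f\mapsto1-f$. We assume that $\mathcal M$ contains no symmetric game with $L$ or $L+1$ players, and does not contain $\mathrm{AT}_{2L+1}$. Every $f\in\mathcal M$ is totally unate. Also $f(\emptyset)\ne f(X)$, since otherwise $f$ has constant minors of all arities.

Put $\nu=2^{-L-1}$. The next lemma uses the random minors of Brakensiek et al. (2023).

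**Lemma 11.** *For every $f\in\mathcal M$ and every scheme with one type, there are $p<q$ such that $\mu_f(p),\mu_f(q)\in[\nu,1-\nu]$. Both are fractions in $(0,1)$ with denominator $L$ or $L+1$. In particular, $q-p\ge1/(L(L+1))$.*

*Proof.* Let $\ell\in\{L,L+1\}$, and send each identity to a uniformly random element of $[\ell]$. In the resulting minor, each coalition of size $i$ wins with probability $\mu_f(i/\ell)$.

Suppose that this probability lies outside $[\nu,1-\nu]$ for all $0<i<\ell$. By a union bound over fewer than $2^\ell$ coalitions, the minor is then symmetric with positive probability, which is impossible. So each $\ell$ supplies one fraction. The two fractions differ because $L$ and $L+1$ are coprime. □

The following theorem is in the spirit of the sharp-threshold result of Banakh and Michno (2026).

**Theorem 12.** *There are $0<\gamma\le1/(2L+2)$ and $0<\alpha\le\nu/(8L(L+1))$ such that every $f\in\mathcal M$ satisfies $\int_{\Omega'}\mathrm{Var}_pf\,dp\ge\alpha$ in its standard scheme. Consequently, every $f\in\mathcal M$ has a player of power greater than $\varepsilon:=\eta_1$.*

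*Proof.* It suffices to bound $V(f)=\int_{[0,1]^2}\mathrm{Var}_pf\,dp$ away from zero. We can then take $\gamma$ and $\alpha$ small, and apply Theorem 10 after negating the inputs in $N$.

Suppose instead that $f_n\in\mathcal M$ and $V(f_n)\le2^{-n}$. We may assume $f_n(\emptyset)=0$, so that the grand coalition wins. Write $\mu_n=\mu_{f_n}$. Since $\sum_nV(f_n)<\infty$, we have $\mu_n(1-\mu_n)\to0$ almost everywhere. By Lemma 11, after passing to a subsequence there are fixed $p<q$ with $\mu_n(p,p),\mu_n(q,q)\in[\nu,1-\nu]$.

If $s>p$ and $t<p$, the variance is at least $\nu(1-\mu_n(s,t))$ throughout $[p,s]\times[t,p]$. Hence $\mu_n(s,t)\to1$. In the same way, $\mu_n(s,t)\to0$ if $s<q$ and $t>q$.

Put $\Delta=q-p$. Choose integers $c>1/\Delta$ and $r$ with $\Delta Lc<r<\Delta(L+1)c$, and let

$$w=\Big(\frac1{(L+1)c},\ \frac1{Lc}\Big).$$

Take $z=(s,t)$ with $s$ slightly above $p$ and $t$ slightly below $p$. The first coordinate of $z+rw$ is less than $q$. Its second coordinate is greater than $q$ and less than $q+\Delta/L\le1$. Thus $\mu_n(z)\to1$ and $\mu_n(z+rw)\to0$.

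Choosing $z$ outside a null set and passing to a subsequence, we may assume that $\mu_n(z+iw)$ tends to 0 or 1 for each $i=0,\dots,r$. For some $i$, the limit is 1 at $z+iw$ and 0 at $z+(i+1)w$. Couple the random coalitions for these two points so that $x\subseteq x'$ and $Z=x'\setminus x$ has the product law with parameters $w$. With probability tending to 1, we have $f_n(x)=1$ and $f_n(x')=0$. In that event $Z$ is not positive, so it is negative.

Now distribute the players of $P$ uniformly and independently among sets $S_1,\dots,S_{L+1}$, and those of $N$ among sets $T_1,\dots,T_L$. Each $S_i\cup T_j$ can be split at random into $c$ sets, each distributed as $Z$. By (F1), for large $n$ there is an outcome in which every $S_i\cup T_j$ is negative. Merge each of the $2L+1$ sets into one player.

Consider a coalition made of $u$ sets $S_i$ and $v$ sets $T_j$. If $u\le v$, it is negative by (F1), so it loses, as the empty coalition does. If $u>v$, its complement is negative, so it wins, as the grand coalition does. The minor is therefore $\mathrm{AT}_{2L+1}$, a contradiction. □

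From now on $\gamma$, $\alpha$ and $\varepsilon$ are fixed as in Theorem 12.

## 6. Annexation and Merging

Call a unate game *$(k,K)$-nearly monotone* if, for some signature, $P$ contains $K$ pairwise disjoint, possibly empty sets $S$ of size at most $k$ such that $S\cup N$ is positive. In words, many small coalitions can each annex all the negative players and stay positive. We treat the games without this property first.

### 6.1 Annexation

Let $N_\rho$ be the random subset of $N$ containing each player independently with probability $\rho$. Put

$$\beta=\varepsilon/6,\qquad \sigma=\min\{\gamma,\varepsilon/4\},\qquad \tau=\frac{\varepsilon\gamma^{2d+1}}{16d}.$$

Choose an integer $r$ with $(1-\beta)^r\le\varepsilon/4$, and an integer $\ell$ such that $\rho=1/\ell$ is at most $\min\{\sigma/r,\ \gamma/d,\ \beta/(2d)\}$. Finally, choose an integer $u$ with $\ell2^{-u}<\beta^2$, and put $k=2d\ell(1+u)$.

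A powerful player can annex a few weak opponents and a small random sample of all opponents without changing sign.

**Lemma 13.** *Let $f\in\mathcal M$, and let $z\in P$ satisfy $\varphi_z(f)\ge\varepsilon$. Let $R\subseteq N$ consist of at most $2d$ players of power less than $\tau$. Then $\{z\}\cup R\cup N_\rho$ is negative with probability at most $\beta$. In particular, $\{z\}\cup R$ is positive.*

*Proof.* Put $Z=\{z\}\cup R$. Pass from $x\cup\{z\}$ to $x\cup Z$, and from $x\setminus\{z\}$ to $x\setminus Z$, one player at a time. By (F2),

$$g_Z(f)\ge\varepsilon-4d\gamma^{-2d-1}\tau=3\varepsilon/4.\tag{2}$$

Suppose that $Z\cup N_\rho$ is negative with probability greater than $\beta$. The set $N_\sigma$ can be coupled to contain $r$ independent copies of $N_\rho$. By (F1), $Z\cup N_\sigma$ is then negative with probability at least $1-\varepsilon/4$.

For $(s,t)\in\Omega$, couple coalitions $x\subseteq x'$ with parameters $(s,t)$ and $(s,t+\sigma)$ so that $x'\setminus x$ is distributed as $N_\sigma$. Whenever $Z\cup(x'\setminus x)$ is negative, $f(x'\cup Z)\le f(x\setminus Z)$. Writing $\mu^+(s,t)=\mathbb Ef(x\cup Z)$, we obtain

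$$I_Z(s,t)\le\mu^+(s,t)-\mu^+(s,t+\sigma)+\varepsilon/4.$$

Since $0\le\mu^+\le1$, integration gives $g_Z(f)\le\sigma+\varepsilon/4\le\varepsilon/2$. This contradicts (2).

If $Z$ were negative, then $Z\cup N_\rho$ would always be negative. So $Z$ is positive. □

In a game that is not nearly monotone, most small sets of positive players are outweighed in one of two ways.

**Lemma 14.** *If $f\in\mathcal M$ is not $(k,K)$-nearly monotone, then for any signature there is a set $J$ of at most $kK$ players for which one of the following holds.*

*(A) For some $y\in N$, the coalition $S\cup\{y\}$ is negative for every $S\subseteq P\setminus J$ with $|S|\le2d$.*

*(B) For every $S\subseteq P\setminus J$ with $|S|\le d$, the coalition $S\cup N_\rho$ is negative with probability at least $1-\beta$.*

*Proof.* Take a largest family of pairwise disjoint sets $S\subseteq P$ with $|S|\le k$ and $S\cup N$ positive. Its union $J_0$ has at most $k(K-1)$ players. Suppose that (A) and (B) both fail for every $J$ of size at most $kK$. We construct a further member of the family. Each time we use the failure of (A) or (B), we take $J$ to be $J_0$ together with the at most $k$ positive players chosen so far.

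Since (B) fails, we can choose disjoint sets $S_1,\dots,S_{2\ell}\subseteq P\setminus J_0$, of size at most $d$, such that each family

$$\mathcal T_i=\{T\subseteq N: S_i\cup T\text{ is not negative}\}$$

contains $N_\rho$ with probability greater than $\beta$. By (F1), each $\mathcal T_i$ is closed under taking subsets.

Distribute the players of $N$ uniformly and independently among $\ell$ parts, so that each part is distributed as $N_\rho$. Apply Theorem 4 to part $i$ and the families $\mathcal T_{2i-1},\mathcal T_{2i}$. Since $\ell2^{-u}<\beta^2$, there is an outcome in which every part is covered, apart from fewer than $u$ players, by one member of each of its two families. Hence $N$ can be partitioned into sets $T_i\in\mathcal T_i$, for $i\in[2\ell]$, and at most $\ell u$ leftover players.

Since (A) fails, for each leftover player $y$ we can choose a set $S'_y\subseteq P\setminus J_0$ of size at most $2d$, disjoint from all earlier choices, such that $S'_y\cup\{y\}$ is not negative.

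Let $S$ be the union of all the sets $S_i$ and $S'_y$. It has at most $2d\ell+2d\ell u=k$ players and avoids $J_0$. By total unateness, $S\cup N$ is a disjoint union of positive coalitions, so it is positive. This contradicts the choice of the family. □

**Theorem 15.** *For every $K$ there is a constant $C_1$ with the following property. Let $f\in\mathcal M$, and suppose that neither $f$ nor $1-f$ is $(k,K)$-nearly monotone. Then there is a set $J(f)$ of at most $C_1$ players such that, for every $d$-to-1 map $\pi$ that is injective on $J(f)$, some player in $\pi(J(f))$ has power at least $\gamma\varepsilon/2$ in $f^\pi$.*

*Proof.* By Theorem 12, some player $z$ has $\varphi_z(f)>\varepsilon$. Replacing $f$ by $1-f$ if necessary, assume $z\in P$. Let $J(f)$ consist of the set $J$ from Lemma 14, the player $y$ if (A) holds, and all players of power at least $\tau$. It contains $z$ and has at most $kK+1+2/(\gamma\tau)$ members.

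By Theorem 12 again, some fiber $b$ has power greater than $\varepsilon$ in $f^\pi$. If $b$ meets $J(f)$, we are done, so assume that it does not. We will choose a fiber $B$ that meets $J(f)$, necessarily in exactly one player.

Fix $p\in\Omega$ in the standard scheme of $f^\pi$, and let $x\subseteq X$ be the union of the joining fibers other than $b$ and $B$. Fixing $x$ leaves a game on the two players $b$ and $B$. Call $x$ *bad* if this game depends on $b$ but not on $B$. If the game depends on $B$, then $B$ is pivotal for at least one vote of $b$. Therefore

$$\Pr[B\text{ is pivotal}]\ge\gamma\big(\Pr[b\text{ is pivotal}]-\Pr[x\text{ is bad}]\big).\tag{3}$$

There are three cases.

- *The player $b$ is negative in $f^\pi$.* Let $B$ be the fiber of $z$. Lemma 13 with $R=(b\cup B)\cap N$, together with (F1), shows that $b\cup B$ is positive. A bad $x$ would have $f(x)=1$ and $f(x\cup b\cup B)=0$. So no $x$ is bad.

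- *The player $b$ is positive in $f^\pi$, and (A) holds.* Let $B$ be the fiber of $y$. Property (A) with $S=(b\cup B)\cap P$, together with (F1), shows that $b\cup B$ is negative. A bad $x$ would have $f(x)=0$ and $f(x\cup b\cup B)=1$. So no $x$ is bad.

- *The player $b$ is positive in $f^\pi$, and (B) holds.* Let $B$ be the fiber of $z$, and let $T=N_\rho$. Each fiber meets $T$ with probability at most $d\rho\le\gamma$. We can therefore couple $T$ with $x$, fiber by fiber, so that $T\setminus(b\cup B)\subseteq x$.

  The set $T$ avoids $b\cup B$ with probability at least $1-2d\rho\ge1-\beta$. By (B) and (F1), $b\cup T$ is negative with probability at least $1-\beta$. By Lemma 13 with $R=B\cap N$, and by (F1), $B\cup T$ is positive with probability at least $1-\beta$. When all three events occur, $T\subseteq x$ and
  $$f(x\cup B)\ge f(x\setminus T)\ge f(x\cup b).$$
  A bad $x$ has $f(x\cup B)=0$ and $f(x\cup b)=1$. So $\Pr[x\text{ is bad}]\le3\beta$.

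The choice of $B$ does not depend on $p$. Integrating (3) gives $\varphi_B(f^\pi)\ge\gamma(\varepsilon-3\beta)=\gamma\varepsilon/2$. □

### 6.2 Merging

In a monotone game, a single merge can move the power to an unrelated player (Brakensiek et al., 2023, Theorem 5.1). We therefore consider many merges at once and interpolate between them. All schemes in this subsection have one type.

Put $m=\lceil2/(\gamma\varepsilon)\rceil$ and $D=d^m$. Let $X=X_1\times\dots\times X_n$ with $n\ge m$, and for $j\in[m]$ let $\pi_j$ be a $d$-to-1 map on $X_j$. For $a\in\{0,1\}^m$, the *$a$-blocks* are the nonempty fibers of the map that applies $\pi_j$ in each position $j$ with $a_j=1$ and leaves the other positions unchanged. We take the $(1,\dots,1)$-blocks as units. Each has at most $D$ players.

For $\lambda\in[0,1]^m$, define a scheme $Q(\lambda)$ as follows. For every $a$, activate each $a$-block independently with probability

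$$\min\{1,\ 2-2\|\lambda-a\|_\infty\}.$$

This probability is 1 for some $a$, so the active blocks cover $X$. The identities are the connected components of the hypergraph of active blocks. We write $g_U(f,\lambda)$ for $g_U(f)$ in this scheme.

For $j\in[m]$ and $c\in\{0,1\}$, a *$(j,c)$-cell* is an $a$-block for which $a_j=c$ and all other entries of $a$ equal 1. If $\lambda_j=c$, only blocks with $a_j=c$ can be active. In that case $Q(\lambda)$ is also a scheme whose units are the $(j,c)$-cells.

**Theorem 16.** *There are constants $\theta>0$ and $C_2$, depending only on $\alpha$, $\gamma$ and $d$, with the following property. Let $h$ be a monotone game on $X$ such that $\int_{\Omega'}\mathrm{Var}_ph\,dp\ge\alpha$ in every scheme with the above units. Then:*

*(i) For each $j$ and $c$, at most $C_2$ of the $(j,c)$-cells $U$ satisfy $g_U(h,\lambda)\ge\theta/2$ for some $\lambda$ with $\lambda_j=c$.*

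*(ii) For some $j$ there are a $(j,0)$-cell $U_0$, a $(j,1)$-cell $U_1\supseteq U_0$, and points $\lambda^0,\lambda^1$ such that $\lambda^c_j=c$ and $g_{U_c}(h,\lambda^c)\ge\theta$ for $c=0,1$.*

*Proof.* Put

$$\eta=\tfrac12\min\{\varepsilon,\eta_D\},\qquad M=2\gamma^{-D}/\eta,\qquad\theta'=\varepsilon\gamma^{DM},\qquad\theta=\theta'\gamma^D/d.$$

(i) A cell contains at most $2^mD$ blocks. Between two points $\lambda,\lambda'$ of the facet $\lambda_j=c$, its random partition therefore changes by at most $2^{m+1}D\|\lambda-\lambda'\|_\infty$ in total variation. By Lemma 9, the facet has a grid of bounded size such that each cell counted in (i) has $g_U\ge\theta/4$ at some grid point. By Lemma 8, each grid point accounts for at most $8\gamma^{-D}/\theta$ cells.

(ii) Let $H_j^c$ be the set of units $B$ with $g_B(h,\lambda)\ge\theta'$ for some $\lambda$ with $\lambda_j=c$. It suffices to find a unit $B\in H_j^0\cap H_j^1$. Indeed, $B$ is a $(j,1)$-cell, and it is a union of at most $d$ cells of type $(j,0)$. When $\lambda_j=0$, adding these cells one at a time and using (F2) gives $g_B\le\gamma^{-D}\sum_Ug_U$. So one of them can serve as $U_0$.

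Suppose that $H_j^0\cap H_j^1=\emptyset$ for all $j$. Give each unit $B$ a vector $v_B\in\mathbb R^m$ whose $j$-th entry is strictly positive if $B\in H_j^0$, and strictly negative otherwise. These conditions are open, so we can choose the vectors so that any $m$ or fewer of them are linearly independent.

For a vector $y=(y_B)$ with entries in $[0,1]$, let $Q(\lambda,y)$ be the scheme in which each unit $B$ forms a single identity with probability $y_B$, and otherwise behaves as in $Q(\lambda)$. Let $G_B$ be the value of $g_B(h)$ in this scheme. It is continuous in $(\lambda,y)$. Put

$$\Phi=\sum_B\max\{G_B-\varepsilon,0\}\,v_B,$$

and let $\mathrm{clip}$ denote the nearest-point map from $\mathbb R$ to $[0,1]$. By Brouwer's theorem, there is a point $(\lambda,y)$ with

$$\lambda_j=\mathrm{clip}(\lambda_j+\Phi_j)\ \text{ for all }j,\qquad y_B=\mathrm{clip}(G_B/\eta-1)\ \text{ for all }B.\tag{4}$$

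At this point, let $W=\{B:G_B>\varepsilon\}$. We establish three properties of $W$.

- *$W$ is nonempty.* A unit of width greater than 1 has $y_B<1$, and hence $G_B<2\eta\le\eta_D$. Theorem 10 now gives a unit with $G_B>\eta_1=\varepsilon$.

- *$|W|\le m$.* Each $B\in W$ has $G_B>2\eta$, so $y_B=1$ and $B$ has width 1. Lemma 8 gives $|W|\le2/(\gamma\varepsilon)$.

- *Each $B\in W$ has $g_B(h,\lambda)\ge\theta'$.* A unit with $y_B>0$ has $G_B>\eta$, so there are at most $M$ such units, by Lemma 8. Thus (F2) gives $G_B\le\gamma^{-DM}g_B(h,\lambda)$.

If $\lambda_j=0$, then $W\subseteq H_j^0$, so $\Phi_j>0$, contradicting (4). If $\lambda_j=1$, then $W\subseteq H_j^1$, so $W$ avoids $H_j^0$ and $\Phi_j<0$, again contradicting (4). Hence $\lambda$ is an interior point, and (4) gives $\Phi=0$. This is a nontrivial linear dependence among at most $m$ of the vectors $v_B$, which is impossible. □

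For an arbitrary game $f$ on $X$, call a $(j,c)$-cell $U$ *marked* if $|g_U(f,\lambda)|\ge3\theta/4$ for some $\lambda$ with $\lambda_j=c$.

**Corollary 17.** *There is a constant $K$, depending only on $\mathcal M$ and $d$, with the following property. Let $f\in\mathcal M$ be a game on $X$ such that $f$ or $1-f$ is $(k,K)$-nearly monotone. Then for each $j$ and $c$ there are at most $C_2$ marked $(j,c)$-cells. Moreover, for some $j$, a marked $(j,0)$-cell lies inside a marked $(j,1)$-cell.*

*Proof.* Negating $f$ does not change which cells are marked, so assume that $f$ is nearly monotone. The game $h(S)=f(S\cap P)$ is monotone, and $h\ge f$. Put

$$\delta=\min\Big\{\frac\nu2,\ \frac1{2L(L+1)},\ \frac{\theta\gamma^D}8\Big\},$$

and choose $K$ with $(1-\delta^k)^{K/(kD)}\le\delta$.

Consider any scheme with our units. Each of the $K$ sets $S$ in the definition of near monotonicity meets units containing at most $kD$ players in total. So we can greedily select at least $K/(kD)$ of these sets such that no two meet the same unit.

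Give each identity an independent uniform arrival time in $[0,1]$, and let $x_p$ be the set of players present at time $p$. Let $p\le1-\delta$. Each selected set arrives entirely within $(p,p+\delta]$ with probability at least $\delta^k$, independently of the others. With probability at least $1-\delta$ some selected set $S$ does so, and then

$$f(x_{p+\delta})\ge f\big((x_p\cap P)\cup S\cup N\big)\ge f(x_p\cap P)=h(x_p).$$

It follows that

$$\mu_f(p+\delta)\ge\mu_h(p)-\delta\qquad\text{and}\qquad\int_0^1(\mu_h-\mu_f)\,dp\le2\delta.\tag{5}$$

Take $p<q$ from Lemma 11. Then $\mu_h(p)\ge\nu$, and (5) gives $\mu_h(q-\delta)\le1-\nu/2$. The variance of $h$ is therefore at least $\nu/4$ on $[p,q-\delta]$. This interval lies in $\Omega'$ and has length at least $1/(2L(L+1))$. Hence $h$ satisfies the hypothesis of Theorem 16.

Finally, (F2) applied to $h-f\ge0$, together with (5), gives

$$|g_U(f,\lambda)-g_U(h,\lambda)|\le2\delta\gamma^{-D}\le\theta/4$$

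for every $(j,c)$-cell $U$ and every $\lambda$ with $\lambda_j=c$. So each marked cell is counted in Theorem 16(i), and the two cells in Theorem 16(ii) are marked. □

## 7. Complexity of Unate Promise Problems

The two parts of Section 6 cover all games in $\mathcal M$, and we can use both in one reduction.

**Theorem 18.** *Let $\Gamma$ be a unate Boolean template. If $\mathrm{Pol}(\Gamma)$ contains symmetric games, alternating threshold games, or negated alternating threshold games with arbitrarily many players, then $\mathrm{PCSP}(\Gamma)$ is in P. Otherwise it is NP-hard.*

*Proof.* The first statement follows from Theorem 2. In the remaining case,

$$\mathcal M=\{f,\ 1-f: f\in\mathrm{Pol}(\Gamma)\}$$

satisfies the assumptions of Section 5 for some $L$. Take $K$ from Corollary 17, and then $C_1$ from Theorem 15. Fix an integer $n>\max\{m,C_1^2\}$, and put $C=C_1+4/(\gamma^2\varepsilon)+C_2$. These constants depend only on $\Gamma$ and $d$. We reduce from Theorem 1 with $\delta<1/(nC^2)$.

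*Construction.* We use the standard encoding of minor conditions (Barto et al., 2021). For each $n$-tuple $q$ of vertices, let $X_q$ be the product of the alphabets of its entries. Introduce a variable $(q,S)$ for each $S\subseteq X_q$. For each relation $R_i$ and each matrix with columns in $R_i$ indexed by $X_q$, impose the $i$-th constraint on the variables given by the rows.

Suppose that $q$ has the left end of an edge $e$ in position $j$, and that $q'$ is obtained by replacing it with the right end. Let $\pi:X_q\to X_{q'}$ apply $\pi_e$ in position $j$. Identify each variable $(q',S)$ with $(q,\pi^{-1}(S))$. The construction takes polynomial time.

*Completeness.* A labeling that satisfies all edges selects one element of each $X_q$. Set $(q,S)$ to 1 exactly when $S$ contains this element. This respects the identifications and satisfies every strong constraint.

*Soundness.* An assignment satisfying the weak constraints gives polymorphisms $f_q$, with $f_{q'}=f_q^\pi$ for all $q,q',\pi$ as above. Fix a position $j$ and edges $e_i$ for all $i\ne j$. For a vertex $w$ on either side, let $F$ be the game of the tuple that has $w$ in position $j$ and the left end of $e_i$ in each other position $i$. Give $w$ a list of labels, consisting of the $j$-th entries of the following players.

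1. The players in $J(F)$, if neither $F$ nor $1-F$ is $(k,K)$-nearly monotone.
2. The players of power at least $\gamma\varepsilon/2$ in $F$.
3. If $j\le m$, the players in the marked $(j,0)$-cells of $F$, provided there are at most $C_2$ such cells. These cells and their marking are defined using only the maps $\pi_{e_i}$ with $i\in[m]\setminus\{j\}$.

All players in a $(j,0)$-cell have the same $j$-th entry, so the list has at most $C$ labels. It depends only on $j$, $w$ and the edges $e_i$ with $i\ne j$.

We claim that for every tuple $(e_1,\dots,e_n)$ of edges there is a $j$ such that $\pi_{e_j}$ sends a listed label of the left end of $e_j$ to a listed label of its right end. Let $f$ be the game of the tuple of left ends. Its player set is $\Sigma^n$. Let $\hat\pi_j$ apply $\pi_{e_j}$ in position $j$. The two lists for $e_j$ are computed from $f$ and $f^{\hat\pi_j}$.

Suppose first that neither $f$ nor $1-f$ is $(k,K)$-nearly monotone. Two distinct players are merged by $\hat\pi_j$ only if they differ in position $j$ alone. So each pair of players in $J(f)$ is merged by at most one of these maps. Since $n>C_1^2$, some $\hat\pi_j$ is injective on $J(f)$. The claim follows from Theorem 15 and items 1 and 2.

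Otherwise, apply Corollary 17 with the maps $\pi_{e_1},\dots,\pi_{e_m}$. It gives a position $j$ and marked cells $U_0\subseteq U_1$ of $f$. By item 3, the $j$-th entry of $U_0$ is on the left list.

For the right list, consider the scheme on the players of $f^{\hat\pi_j}$ with $\lambda_j=0$. Each of its active blocks has a fixed $j$-th entry, and the players whose $j$-th entry lies outside the image of $\pi_{e_j}$ are dummies. Taking preimages under $\hat\pi_j$ turns this scheme into the scheme on $\Sigma^n$ with $\lambda_j=1$ and the other parameters unchanged. Hence the marked $(j,0)$-cells of $f^{\hat\pi_j}$ correspond bijectively, by taking preimages, to the marked $(j,1)$-cells of $f$. There are at most $C_2$ of them, and $\hat\pi_j(U_1)$ is one. Its $j$-th entry is therefore on the right list, and it is the image under $\pi_{e_j}$ of the $j$-th entry of $U_0$. This proves the claim.

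Now draw $e_1,\dots,e_n$ independently. Some fixed $j$ satisfies the claim with probability at least $1/n$, and we can fix the edges $e_i$ with $i\ne j$ so that this remains true for a random $e_j$. Give each vertex a uniformly random label from its list, or any label if the list is empty. A random edge is then satisfied with probability at least $1/(nC^2)>\delta$. Thus an instance of value at most $\delta$ yields a "no"-instance of $\mathrm{PCSP}(\Gamma)$. □

**Corollary 19.** *Let $\Gamma$ be a unate Boolean template.*

*(i) Either BLP+Affine solves $\mathrm{PCSP}(\Gamma)$, or the problem is NP-hard.*

*(ii) Suppose there are $p\in(0,1)$ and $\delta>0$ such that every polymorphism has a player who is pivotal with probability at least $\delta$ when the others join independently with probability $p$. Then $\mathrm{PCSP}(\Gamma)$ is NP-hard.*

*Proof.* Part (i) follows from Theorems 2 and 18. For (ii), a symmetric unate game is a constant, a threshold on the coalition size, or the negation of one. In such a game with $n$ players, and in $\mathrm{AT}_n$ and its negation, each player is pivotal with probability $O(n^{-1/2})$ for fixed $p$. So these games occur in $\mathrm{Pol}(\Gamma)$ only with boundedly many players. □

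**Remark 20.** Part (ii) is the unate hardness theorem of Banakh and Michno (2026) for biased influences, with Theorem 1 in place of the Rich 2-to-1 Conjecture. Our proof needs $d$ to stay fixed as the soundness tends to zero, because the list size $C$ depends on $d$. The results of Sections 4–6 hold for every $d$ and do not rely on Theorem 1.

## 8. Conclusions

Bounds on splitting and annexation lead to a complete classification of unate Boolean promise CSPs in their decision form. The tractable cases are those already explained by symmetric and alternating threshold polymorphisms. Table 1 compares this with the earlier results.

| Polymorphisms | Result | Source of hardness | Reference |
|---|---|---|---|
| Monotone | Dichotomy | Rich 2-to-1 Conjecture | Brakensiek et al. (2023) |
| Linear threshold | Dichotomy | Smooth Label Cover | Banakh & Kozik (2024) |
| Unate | Sufficient conditions on each side | Rich 2-to-1 Conjecture | Banakh & Michno (2026) |
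| Unate | Dichotomy | $d$-to-1 theorem | Theorem 18 |

Table 1: Classifications of Boolean promise CSPs by type of polymorphism

We do not know whether ordinary smooth Label Cover can replace Theorem 1. Another open case is that of polynomial threshold polymorphisms of bounded degree, also raised by Banakh and Michno. There a coalition need not have a sign, so the annexation arguments of Section 6.1 are unavailable.
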